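\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\vphi}{\varphi}
\newcommand{\ot}{\otimes}
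\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\begin{center}
{\Large\bf Borel fields of factors and the complexity\\[1ex] of classification up to finite index}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that isomorphism up to finite Jones index is a complete analytic equivalence relation, both on II$_1$ factors with separable predual and on injective factors of type III$_0$. It is therefore strictly more complex than isomorphism of factors, and than every orbit equivalence relation of a Polish group action. Index $2$ suffices: given any analytic equivalence relation $E$ on a standard Borel space $X$, we construct a Borel field $(M_x)_{x \in X}$ of II$_1$ factors such that $M_x$ and $M_y$ have isomorphic subfactors of index $2$ when $x E y$, and are not even W$^*$-correlated otherwise. We also prove that commensurability and von Neumann equivalence of countable groups are complete analytic equivalence relations, as is the relation of having a common finite extension between ergodic probability measure preserving transformations.
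\end{abstract}

\section{Introduction}

Reduction theory presents a von Neumann algebra with separable predual as a field of factors $(M_x)_{x \in X}$ over a standard Borel space. Vaes and Wouters \cite{VW24} give a uniform treatment of such Borel fields and construct universal ones. As explained in \cite[Remark 12.9]{VW24}, this makes the complexity of a classification problem independent of any coding. For each notion of equivalence between factors, one can ask which equivalence relations on $X$ arise by comparing the fibers of a Borel field. We answer this question for the classification up to finite index: all analytic equivalence relations arise.

An equivalence relation $E$ on a standard Borel space is \emph{Borel reducible} to another one $E'$ if there is a Borel map $\psi$ such that $x E y$ if and only if $\psi(x) E' \psi(y)$. An analytic equivalence relation is called \emph{complete} if every analytic equivalence relation is Borel reducible to it. This is much stronger than being a complete analytic set of pairs. The known examples include bi-embeddability of countable graphs \cite{LR05} and of countable groups \cite{Wil14}, and linear isomorphism of separable Banach spaces \cite{FLR09}.

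Isomorphism of II$_1$ factors is a complete analytic set by \cite{ST09}, a fact that lies behind the counterexample in \cite[Proposition 9.1]{VW24}. The same is true for conjugacy of ergodic transformations by \cite{FRW11}. Neither is a complete analytic equivalence relation. Indeed, just like isomorphism of countable groups, both are reducible to the orbit equivalence relation of a Polish group action, and such relations are never complete by \cite{KL97}.

In each of these three subjects, it is natural to disregard finite index. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. Two factors $M$ and $M'$ are \emph{virtually isomorphic} if $M \ovt B(\ell^2)$ is isomorphic to a subfactor of $M' \ovt B(\ell^2)$ that has finite index in the sense of \cite{Jon83,Kos86}. For II$_1$ factors, this notion goes back to \cite{Pop86} and means that there is a nonzero $M$-$M'$-bimodule of finite dimension on both sides. Coarser still is the von Neumann equivalence of \cite{IPR19}, which is defined for groups and for finite von Neumann algebras. For II$_1$ factors, it is the same as being \emph{W$^*$-correlated} in the sense of \cite{DrV25}.

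Much less is known about the complexity of these coarser relations. For finitely generated groups, commensurability is Borel with countable classes. When finite kernels are allowed as well, it remains Borel but becomes strictly more complex than isomorphism \cite{Tho03}. Rigidity theorems up to virtual isomorphism have been proven for specific families of factors, see e.g.\ \cite{DoV24}. The first uncountable family of groups that are pairwise not von Neumann equivalent was only found in \cite{DrV25}.

Our main result, Theorem \ref{thm.main}, says that \emph{each of the following is a complete analytic equivalence relation.}
\begin{itemize}
\item Virtual isomorphism of II$_1$ factors, and of factors of each of the types II$_\infty$ and III$_\lambda$.
\item Virtual isomorphism of injective factors of type III$_0$.
\item Commensurability of countable groups.
\item W$^*$-correlation of II$_1$ factors, and von Neumann equivalence of countable groups.
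\item Having a common finite extension, for ergodic probability measure preserving transformations.
\end{itemize}
So classifying up to finite index is strictly harder than classifying up to isomorphism. For instance, there is no Borel way to attach to a II$_1$ factor a separable C$^*$-algebra, or another factor, whose isomorphism class is a complete invariant for virtual isomorphism. All our reductions only use inclusions and extensions of index $2$, the smallest value above $1$ that the Jones index can take.

The common source of these results is in Section \ref{sec.core}. Given an analytic equivalence relation $E$, we construct homomorphisms $\rho_x$ from $\Sigma = \bigoplus_\N \Z/2\Z$ into a fixed Polish group $\cG$. The group $\Sigma$ has continuum many subgroups of index $2$, and we use one of them for each witness of a statement $x E y$. On that subgroup, $\rho_x$ and $\rho_y$ are conjugate. When $x$ and $y$ are inequivalent, the Littlewood--Offord inequality shows that $\rho_x$ and $\rho_y$ are not even conjugate by a random element of $\cG$ whose law is invariant.

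In Section \ref{sec.graph}, we let $\cG$ act on a countable graph $S$ in such a way that every quantum endomorphism of $S$ determines a spectral measure on $\cG$. In Section \ref{sec.modules}, we show that suitable modules over a graph product $N$ of hyperbolic property (T) groups give rise to quantum endomorphisms of the graph. This uses the deformation/rigidity methods of \cite{Pop06,Oza04,IPP08,PV14}, which were applied to graph products in \cite{CDD22,DrV25,HI25}. In Section \ref{sec.groups}, we combine the three preceding sections to treat the groups $N \rtimes_{\rho_x} \Sigma$ and their von Neumann algebras.

Property (T) is of no use for injective factors. In Section \ref{sec.ergodic}, we replace it by Rudolph's minimal self-joinings \cite{Rud79}, obtain the result for ergodic transformations and pass to factors through the flow of weights. In Section \ref{sec.complete}, we check that the relations above are analytic and collect the consequences.

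All factors in this paper have separable predual.

\section{Analytic equivalence relations and subgroups of index two}\label{sec.core}

From now on, $E$ is an analytic equivalence relation on $X = \{0,1\}^\N$. This is no restriction: every standard Borel space embeds into $X$, and we can extend $E$ by equality.

\begin{theorem}\label{thm.core}
There exist a Polish group $\cG$, a countable elementary abelian $2$-group $\Sigma$ and injective homomorphisms $\rho_x : \Sigma \to \cG$, depending continuously on $x \in X$, with the following properties.
\begin{enumerate}
\item A decreasing sequence of open subgroups $U_n$ forms a neighborhood basis of the identity, and every decreasing sequence of cosets $f_n U_n$ has a nonempty intersection.
\item There is an open normal subgroup $\cA$ containing all $U_n$ such that $\cG = \cA \rtimes \rho_x(\Sigma)$ for all $x$.
\item If $x E y$, there are a surjective homomorphism $\chi : \Sigma \to \F_2$ and elements $a_0,a_1 \in \cG$ such that
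\[
\rho_y(g) \, a_i = a_{i+\chi(g)} \, \rho_x(g) \quad\text{for all $g \in \Sigma$ and $i \in \F_2$.}
\]
\item If the coset space $\rho_y(\Sigma) \backslash \cG$ carries a probability measure that is invariant under right multiplication by $\rho_x(\Sigma)$, then $x E y$.
\end{enumerate}
\end{theorem}

By point 2, the coset space in point 4 can be identified with the Polish space $\cA$.

\begin{proof}
Choose a closed set $C \subset X \times X \times \N^\N$ that projects onto $E$. Let $X_n$ and $C_n$ be the countable sets of initial segments of length $n$ of elements of $X$ and $C$. We denote the first two coordinate maps by $\alpha,\beta : C \to X$ and $\alpha,\beta : C_n \to X_n$. Let $\Sigma$ be the additive group of functions $C \to \F_2$ generated by the indicator functions $1_t$ of the cylinder sets, for $t \in C_n$ and $n \geq 0$. It is countably infinite and contains the constant function $1$.

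Put $I_n = (C_n \times \F_2) \sqcup (X_n \times \Sigma)$ and let $\Z[I_n]$ be the free abelian group with basis $(\delta_j)_{j \in I_n}$. Truncation gives maps $I_{n+1} \to I_n$, and we consider the Polish abelian group
\[
\cB = \varprojlim \Z[I_n] \; .
\]
Every $j \in (C \times \F_2) \sqcup (X \times \Sigma)$ defines an element $\delta_j \in \cB$. A given $g \in \Sigma$ factors through $C_n$ for all large $n$, and then acts on $I_n$ by
\[
g \cdot (t,i) = (t,i+g(t)) \quad\text{on $C_n \times \F_2$,} \qquad g \cdot (w,h) = (w,g+h) \quad\text{on $X_n \times \Sigma$.}
\]
This defines an action of $\Sigma$ on $\cB$ by continuous automorphisms. The formulas $\partial \delta_{(t,i)} = \delta_{\alpha(t)} + \delta_{\beta(t)}$ and $\partial \delta_{(w,h)} = \delta_w$ define a continuous $\Sigma$-invariant homomorphism $\partial : \cB \to \varprojlim \F_2[X_n]$. Write $b_x = \delta_{(x,0)} \in \cB$ for $x \in X$, and put
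\[
\cA = \ker \partial \; , \quad \cG = \cA \rtimes \Sigma \; , \quad \rho_x(g) = (g \cdot b_x - b_x, g) \; , \quad U_n = \{a \in \cA \mid a_n = 0\} \; ,
\]
where $\Sigma$ is discrete. Points 1 and 2 are clear, because $\cA$ is closed in $\cB$.

Fix $x,y \in X$. For $a \in \cA$, we have
\[
\rho_y(g) \, a \, \rho_x(g)^{-1} = g \cdot (a + b_y - b_x) - b_y + b_x \; .
\]
So the bijection $a \mapsto a + b_y - b_x$ from $\cA$ onto $\cB_{x,y} = \partial^{-1}(\delta_x + \delta_y)$ transforms the action $a \mapsto \rho_y(g) a \rho_x(g)^{-1}$ into the given action of $\Sigma$.

3.\ Take $c \in C$ with $\alpha(c) = x$ and $\beta(c) = y$. The elements $\delta_{(c,i)}$ belong to $\cB_{x,y}$ and satisfy $g \cdot \delta_{(c,i)} = \delta_{(c,i+g(c))}$. Put $\chi(g) = g(c)$ and $a_i = \delta_{(c,i)} - b_y + b_x$.

4.\ The assumption gives a $\Sigma$-invariant probability measure $\nu$ on $\cB_{x,y}$. For each $n$, the component of $\mu \in \cB$ in the countable group $\Z[X_n \times \Sigma]$ depends equivariantly on $\mu$. Every nonzero element of this group has an infinite orbit. So for $\nu$-a.e.\ $\mu$, all these components vanish.

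For $\mu \in \cB$, define $d_n \in \Z[C_n]$ by $d_n(t) = \mu_n(t,0) - \mu_n(t,1)$, and let $k_n$ be the size of its support. Since $d_n$ is the image of $d_{n+1}$, the sequence $k_n$ is nondecreasing and the integer $D = \sum_{t \in C_n} d_n(t)$ does not depend on $n$. For $t \in C_n$, the element $1_t \in \Sigma$ changes the sign of $d_n(t)$ and fixes all other values of $d_n$. Conditionally on the function $|d_n|$, the $k_n$ signs are therefore independent and uniformly distributed under $\nu$.

By \cite{Erd45}, a sum of $k$ nonzero integers with independent uniform signs takes any given value with probability at most $2^{-k} \binom{k}{\lfloor k/2 \rfloor} \leq k^{-1/2}$. Thus,
\[
\nu(D = m \text{ and } k_n \geq k) \leq k^{-1/2} \quad\text{for all $m \in \Z$ and $n,k \geq 1$.}
\]
Letting first $n$ and then $k$ tend to infinity, we find that $(k_n)_n$ is bounded $\nu$-a.e.

Fix $\mu \in \cB_{x,y}$ for which $(k_n)_n$ is bounded and the components in $\Z[X_n \times \Sigma]$ vanish. For large $n$, each $t$ in the support of $d_n$ has exactly one successor in the support of $d_{n+1}$, with the same coefficient. As $C$ is closed, we obtain $c_1,\ldots,c_k \in C$ and integers $m_j$ such that $d_n = \sum_j m_j \delta_{c_j|n}$ for all $n$. Since $d_n(t) \equiv \mu_n(t,0) + \mu_n(t,1)$ modulo $2$, it follows that
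\[
\delta_x + \delta_y = \partial \mu = \sum_{j=1}^k m_j \, (\delta_{\alpha(c_j)} + \delta_{\beta(c_j)}) \; .
\]
This equality holds in $\F_2[X]$, which embeds into $\varprojlim \F_2[X_n]$. Add up the coefficients over the $E$-class of $x$. The right hand side gives $0$, because $\alpha(c_j) E \beta(c_j)$. So $y$ lies in the class of $x$.
\end{proof}

We keep the notation of Theorem \ref{thm.core} for the rest of the paper.

\section{Graphs and their quantum endomorphisms}\label{sec.graph}

All graphs are simple. We identify a graph with its vertex set, write $s \sim t$ for adjacency and denote by $\lk t$ the graph induced on the neighbors of $t$. The following is the notion of quantum homomorphism of \cite{MR16}, with the additional commutation condition of \cite{ABSZ17} and without restriction on the dimension.

\begin{definition}
A \emph{quantum endomorphism} of a countable graph $S$ is a family of projections $q(s,t)$, $s,t \in S$, on a nonzero Hilbert space such that the following holds.
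\begin{enumerate}
\item $\sum_t q(s,t) = 1$ for every $s \in S$.
\item If $s \sim s'$, then $q(s,t)$ commutes with $q(s',t')$, and their product is zero unless $t \sim t'$.
\end{enumerate}
\end{definition}

On the Hilbert space $\C$, these are the graph homomorphisms $S \to S$. It is classical that one can prescribe the endomorphisms of a graph by attaching finite graphs as labels, see \cite[Chapter 4]{HN04}. We need labels that quantum endomorphisms also respect.

\begin{proposition}\label{prop.graph}
Put $V = \bigsqcup_n \cG/U_n$. There is a countable graph $S \supset V$ to which the action of $\cG$ extends, by automorphisms and with open stabilizers, such that the following holds.
\begin{enumerate}
\item Every vertex lies in a triangle and there is no clique with four vertices. For every finite $F \subset S$, some vertex outside $F$ has no neighbor in $F$.
\item For every quantum endomorphism $q$ of $S$, there is a unique projection valued measure $Q$ on $\cG$ such that
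\[
q(v,w) = Q(\{f \in \cG \mid f v = w\}) \quad\text{for all $v,w \in V$.}
\]
In particular, every graph homomorphism $S \to S$ coincides on $V$ with a unique element of $\cG$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W$ be the set of pairs $(v,w) \in V \times V$ with $v$ and $w$ in different $\cG$-orbits. Turn $S_0 = V \sqcup W$ into a bipartite graph by joining $(v,w)$ to $v$ and to $w$. Enumerate the $\cG$-orbits in $S_0$ as $O_1,O_2,\ldots$.

Choose finite regular graphs $B_j$, with degree $d_j$ and smallest adjacency eigenvalue $-\lambda_j$, such that both the girth of $B_j$ and the ratio $d_j/\lambda_j$ are larger than $3$ and larger than $|B_k|$ for all $k < j$. This is possible by \cite{LPS88}, where $(p+1)$-regular graphs with arbitrarily large girth and smallest eigenvalue at least $-2\sqrt{p}$ are constructed for every prime $p \equiv 1$ mod $4$. The graphs $B_j$ have no triangles. They are not bipartite, because $\lambda_j < d_j$.

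To obtain $S$, add for every $j$ and $u \in O_j$ a copy $\{u\} \times B_j$ of the graph $B_j$ and join all its vertices to $u$. Put $f(u,b) = (fu,b)$ for $f \in \cG$. The link of $u \in O_j$ consists of a copy of $B_j$ and isolated vertices. The link of a new vertex is a star. Point 1 follows.

To prove 2, we first claim that \emph{if $u \in O_j$ and $r = q(u,t)$ is nonzero, then $t \in O_j$.} For $b \in B_j$ and $t' \in \lk t$, consider the projection $r(b,t') = r \, q((u,b),t')$. We have
\[
\sum_{t' \in \lk t} r(b,t') = r \qquad\text{and}\qquad r(b,t') \, r(b',t'') = 0 \quad\text{if $b \sim b'$ and $t' \not\sim t''$.}
\]
Take a cycle $b_0,\ldots,b_{\ell-1}$ of odd length in $B_j$, and $t_0$ with $r(b_0,t_0) \neq 0$. Expanding the factors $r$ in $r(b_0,t_0) \, r \cdots r \, r(b_0,t_0)$ one by one, we find $t_i \in \lk t$ with
\[
r(b_0,t_0) \, r(b_1,t_1) \cdots r(b_{\ell-1},t_{\ell-1}) \, r(b_0,t_0) \neq 0 \; .
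\]
So $\lk t$ contains a closed walk of length $\ell$, and hence an odd cycle of length at most $|B_j|$. This forces $t \in O_k$ for some $k \leq j$.

Now $\lk t$ has a proper coloring with $m = |B_k|$ colors. Summing $r(b,t')$ over the color classes gives projections $r_b^1,\ldots,r_b^m$ with sum $r$ such that $r_b^i r_{b'}^i = 0$ when $b \sim b'$. Take a unit vector $\xi$ in the range of $r$ and put $\xi_b = (r_b^i \xi - \xi/m)_{i=1}^m$. Then $\|\xi_b\|^2 = 1 - 1/m$, and $\langle \xi_b,\xi_{b'} \rangle = -1/m$ when $b \sim b'$. Therefore,
\[
- |B_j| \, d_j / m = \sum_{b} \sum_{b' \sim b} \langle \xi_b,\xi_{b'} \rangle \geq - \lambda_j \, |B_j| \, (1-1/m) \; .
\]
We get $d_j/\lambda_j < |B_k|$, which excludes $k < j$. The claim is proven.

Take $e = (v,w) \in W$ and $e' = (v',w') \in \cG e$. The only neighbor of $e'$ in $\cG v$ is $v'$. By the claim, $q(e,e') \leq q(v,v')$ and similarly $q(e,e') \leq q(w,w')$. Since the $q(e,e')$ with $e' \in \cG e$ add up to $1$, the projection $q(v,v')$ is the sum of those $q(e,e')$ for which $e' \in \cG e$ has first coordinate $v'$. When $\Stab v \subset \Stab w$, there is only one such $e'$, so that
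\begin{equation}\label{eq.refine}
q(v,fv) \leq q(w,fw) \quad\text{for all $f \in \cG$.}
\end{equation}
Let $o_n \in \cG/U_n$ be the trivial coset. By \eqref{eq.refine}, the partitions of unity $(q(o_n,v))_{v \in \cG/U_n}$ are compatible with the maps $\cG/U_{n+1} \to \cG/U_n$. By point 1 of Theorem \ref{thm.core}, $\cG$ is the inverse limit of the countable sets $\cG/U_n$. Kolmogorov's theorem gives a unique projection valued measure $Q$ with $Q(f U_n) = q(o_n,f o_n)$.

Given $v \in V$, take $n$ so large that $U_n \subset \Stab v$ and $v \notin \cG/U_n$. Applying \eqref{eq.refine} to the pair $(o_n,v)$, we get $Q(\{f \mid fv = w\}) \leq q(v,w)$ for all $w \in V$. Both sides add up to $1$, so equality holds.
\end{proof}

\section{Modules over graph products}\label{sec.modules}

In this section, we fix a tracial von Neumann algebra $(P,\tau)$. For a countable group $\Lambda$, we write $P[\Lambda] = P \ovt L(\Lambda)$ and denote by $(u_h)_{h \in \Lambda}$ the canonical unitaries.

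\begin{definition}
Let $\Gamma$ and $\Lambda$ be countable groups. A \emph{$(\Gamma,\Lambda)$-module} is a Hilbert space $H$ with a unitary representation $\pi$ of $\Gamma$ and a commuting normal right action of $P[\Lambda]$. It is \emph{finite} if it is finitely generated as a Hilbert $P[\Lambda]$-module. For subgroups $A < \Gamma$ and $B < \Lambda$, we let $z(A,B)$ be the projection onto the closed linear span of all finite $(A,B)$-submodules of $H$.
\end{definition}

We use the following remarks freely. Cutting by central projections of $P[B]$, one sees that every $(A,B)$-submodule of finite $P[B]$-dimension lies in the range of $z(A,B)$. A bounded map of $(A,B)$-modules sends finite submodules into finite submodules. So $z(A,B)$ commutes with every operator that commutes with $\pi(A)$ and $P[B]$, and its restriction to an $(A,B)$-submodule is the projection $z(A,B)$ of that submodule. Also, $z(A,B)$ is decreasing in $A$ and increasing in $B$. Finally, writing $R_h \xi = \xi u_h^*$, we have
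\begin{equation}\label{eq.conj}
\pi(g) \, z(A,B) \, \pi(g)^* = z(gAg^{-1},B) \quad\text{and}\quad R_h \, z(A,B) \, R_h^* = z(A,hBh^{-1}) \; .
\end{equation}

Fix a torsion free cocompact lattice $K$ in $\mathrm{Sp}(2,1)$. It is an infinite hyperbolic group with property (T). Let $S$ be the graph of Proposition \ref{prop.graph}. The \emph{graph product} $N$ is generated by copies $K_s$, $s \in S$, of $K$, subject to the relations $[K_s,K_t] = \{e\}$ for $s \sim t$. For $F \subset S$, we denote by $N_F$ the subgroup generated by the $K_s$ with $s \in F$. It is the graph product over $F$. We let $\kappa_t : N \to K_t$ be the retraction that kills all $K_s$ with $s \neq t$, and put $N^t = \ker \kappa_t$.

\begin{proposition}\label{prop.modules}
Let $\Lambda$ be a countable group containing $N$ as a normal subgroup, with $\Lambda/N$ locally finite. Let $H$ be a nonzero finite $(N,\Lambda)$-module such that $z(K_s,\{e\}) = 0$ for all $s \in S$. Then
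\[
q(s,t) = 1 - z(K_s,N^t)
\]
is a quantum endomorphism of $S$.
\end{proposition}

The proof rests on three lemmas, which are versions of known results. In each of them, $A$ and $\Lambda$ are arbitrary countable groups and $H$ is a nonzero finite $(A,\Lambda)$-module. We write
\[
H = p(\C^n \ot L^2(P) \ot \ell^2(\Lambda)) \quad\text{with}\quad p \in D := M_n(\C) \ot P[\Lambda] \; ,
\]
so that $\pi$ takes values in the unitary group of $pDp$. We equip $D$ with the trace $\Tr_n \ot \tau$. For $B < \Lambda$, let $\cN_B = M_n(\C) \ot \langle P[\Lambda],e_{P[B]} \rangle$ be the basic construction, with its canonical trace $\Tr$. For a finite set $F \subset \Lambda/B$, let $e_F \in \cN_B$ be the projection onto the vectors supported in the union of the cosets in $F$. These projections have finite trace and increase to $1$.

The first lemma is Popa's intertwining criterion \cite[Section 2]{Pop06}.

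\begin{lemma}\label{lem.tight}
\begin{enumerate}
\item A vector $\xi \in H$ lies in the range of $z(A,B)$ if and only if
\begin{equation}\label{eq.tight}
\inf_F \; \sup_{a \in A} \|(1-e_F) \pi(a) \xi\| = 0 \; .
\end{equation}
\item If $\xi_1,\ldots,\xi_m \in \ker z(A,B)$, there is a sequence $a_i \in A$ with $\|e_F \pi(a_i) \xi_j\| \to 0$ for all $j$ and all finite $F \subset \Lambda/B$.
\item $z(A,B_1) \wedge z(A,B_2) = z(A,B_1 \cap B_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with 2. Put $z' = p - z(A,B)$. The element of minimal $\|\cdot\|_{2,\Tr}$ in the closed convex hull of $\{\pi(a)^* z' e_F z' \pi(a) \mid a \in A\}$ commutes with $\pi(A)$. It is zero, since otherwise one of its spectral projections gives a nonzero $(A,B)$-submodule of $z'H$ of finite dimension. So a sequence of convex combinations tends to $0$ strongly, and $\inf_a \sum_j \|e_F \pi(a) \xi_j\|^2 = 0$ for every $F$. This proves 2.

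1.\ The vectors satisfying \eqref{eq.tight} form a closed subspace. By 2, it meets $\ker z(A,B)$ trivially. It remains to see that it contains the range of the projection $r$ onto any finite $(A,B)$-submodule. We have $\Tr(r) < \infty$, and for $\eta \in p(\C^n \ot P[\Lambda])$ with operator norm $\|\eta\|_\infty$,
\[
\|(1-e_F) \pi(a) r \eta\| = \|(1-e_F) r \pi(a) \eta\| \leq \|(1-e_F) r\|_{2,\Tr} \, \|\eta\|_\infty \; .
\]
The right hand side tends to $0$ as $F$ grows, and the vectors $r\eta$ are dense in $rH$.

3.\ This follows from 1, because a coset of $B_1$ meets a coset of $B_2$ in at most one coset of $B_1 \cap B_2$.
\end{proof}

\begin{lemma}\label{lem.T}
Assume that $A$ has property (T).
\begin{enumerate}
\item If $\Lambda$ is the union of an increasing sequence of subgroups $\Lambda_k$, then $z(A,\Lambda_k) \neq 0$ for some $k$.
\item If $\Lambda = \Lambda_1 *_{\Lambda_0} \Lambda_2$, then $z(A,\Lambda_1) \neq 0$ or $z(A,\Lambda_2) \neq 0$.
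\end{enumerate}
\end{lemma}

\begin{proof}
1.\ Let $E_k$ be the conditional expectation of $D$ onto $M_n(\C) \ot P[\Lambda_k]$ and put $T_k = p (1 \ot e_{P[\Lambda_k]}) p$. For every $a \in A$,
\[
\Tr(\pi(a) T_k \pi(a)^* T_k) = \|E_k(\pi(a))\|_2^2 \to \|p\|_2^2 \; .
\]
So the vectors $T_k \in L^2(p \cN_{\Lambda_k} p)$ are almost invariant under conjugation by $\pi(A)$. By property (T), this space contains a nonzero invariant vector when $k$ is large. A spectral projection of its absolute value gives a nonzero $(A,\Lambda_k)$-submodule of finite dimension.

2.\ By \cite[Theorem 4.3]{IPP08}, see also \cite[Theorem 5.4]{PV10}, a subalgebra of a corner of a tracial amalgamated free product $D_1 *_{D_0} D_2$ that has the relative property (T) intertwines into $D_1$ or $D_2$. Apply this to $\pi(A)'' \subset pDp$ and $D_i = M_n(\C) \ot P[\Lambda_i]$. For $i=1$ or $i=2$, we get that $p L^2(D) = H^{\oplus n}$ has a nonzero finite $(A,\Lambda_i)$-submodule. Then so does $H$.
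\end{proof}

The third lemma is a special case of the relative solidity that follows from \cite{PV14}; compare the stable solidity of \cite{DrV25}. With property (T), Ozawa's argument \cite{Oza04} gives a short direct proof.

\begin{lemma}\label{lem.solid}
Let $\kappa : \Lambda \to K$ be a surjective homomorphism with kernel $B$. If $A = A_1 \times A_2$ and $A_2$ has property (T), then $z(A_1,B) \neq 0$ or $z(A_2,B) \neq 0$.
\end{lemma}

\begin{proof}
We use two properties of $K$. First, since $K$ is hyperbolic, there are probability measures $\eta_k$ on $K$ such that $\|\eta_{gkh} - g \cdot \eta_k\|_1 \to 0$ as $k \to \infty$, for all $g,h \in K$ (see \cite[Chapter 15]{BO08}). Second, by \cite{CH89}, there are $c \geq 1$ and finitely supported functions $\vphi$ on $K$, converging pointwise to $1$, whose multipliers $m_\vphi$ on $L(K)$ have completely bounded norm at most $c$.

Assume that both projections vanish. Put $M = L(K) \ovt D$ and write $w = \sum_k u_k \ot w(k)$ for $w \in M$. Let $\Delta : D \to M$ be the trace preserving embedding with $\Delta(d u_h) = u_{\kappa(h)} \ot d u_h$ for $d \in M_n(\C) \ot P$ and $h \in \Lambda$. Put $r = \Delta(p)$ and $v_a = \Delta(\pi(a))$. Say that a bounded sequence $w_i \in M$ \emph{escapes} if $\|w_i(k)\|_2 \to 0$ for all $k \in K$. By point 2 of Lemma \ref{lem.tight}, applied to the columns of $p$, both $\{v_a \mid a \in A_1\}$ and $\{v_a \mid a \in A_2\}$ contain an escaping sequence.

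Consider the $M$-bimodule $\cK = \ell^2(K) \ot L^2(D) \ot \ell^2(K)$, with the left action on the first two legs and the right action on the last two. Along an escaping sequence, the operators $\zeta \mapsto v_a \zeta v_a^*$ tend weakly to $0$. So the corresponding representation of $A_2$ on $r \cK r$ has no nonzero invariant vector. By property (T), there is a finitely supported probability measure $\mu$ on $A_2$ such that the operator $T \zeta = \sum_a \mu(a) v_a \zeta v_a^*$ on $\cK$ has norm at most $1/(2c^2)$.

Put $x_a = (m_\vphi \ot \id)(v_a)$ and $y_a = (m_\vphi \ot \id)(v_a^*)$. We have $T \in L(K) \ovt B(L^2(D)) \ovt L(K)^{\mathrm{op}}$. Applying $m_\vphi \ot \id \ot m_\vphi$, we find that $\zeta \mapsto \sum_a \mu(a) x_a \zeta y_a$ has norm at most $1/2$.

Define the isometry
\[
W : L^2(M) \to \cK : W(u_k \ot d) = \sum_{l \in K} \eta_k(l)^{1/2} \, \delta_l \ot d \ot \delta_{l^{-1}k} \; .
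\]
For $x = u_g \ot d_1$, $y = u_h \ot d_2$ and $w \in M$, we have
\[
\|W(xwy) - x W(w) y\|^2 \leq \|d_1\|^2 \, \|d_2\|^2 \sum_{k \in K} \|\eta_{gkh} - g \cdot \eta_k\|_1 \, \|w(k)\|_2^2 \; ,
\]
which tends to $0$ when $w$ runs through an escaping sequence. Take such a sequence $w_i$ in $\{v_a \mid a \in A_1\}$. Since $x_a$ and $y_a$ have finite support in $K$, we get
\[
\limsup_i \Bigl\| \sum_a \mu(a) \, x_a w_i y_a \Bigr\|_2 \leq \frac{1}{2} \|r\|_2 \; .
\]
On the other hand, $v_a w_i v_a^* = w_i$ for $a \in A_2$, so that $\|x_a w_i y_a - w_i\|_2 \leq c \|x_a - v_a\|_2 + \|y_a - v_a^*\|_2$. This bound does not depend on $i$ and tends to $0$ as $\vphi \to 1$. We conclude that $\|r\|_2 \leq \|r\|_2/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.modules}]
For a subgroup $A < N$, put $q(A,t) = 1 - z(A,N^t)$. By \eqref{eq.conj}, this projection commutes with $P[N]$, and with $\pi(A')$ whenever $A'$ normalizes $A$. In that case, it also commutes with all $q(A',t')$. In particular, $q(s,t)$ commutes with $q(s',t')$ if $s = s'$ or $s \sim s'$.

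\emph{Step 1. If $A$ has property (T), every nonzero $(A,N)$-submodule $H_0 \subset H$ contains a nonzero finite $(A,N_F)$-submodule for some clique $F \subset S$} (cf.\ \cite[Theorem 6.1]{CDD22}).

As $N$ is normal, $\ker z(A,N)$ is a finite $(A,\Lambda)$-module. The group $\Lambda$ is an increasing union of subgroups in which $N$ has finite index, and a finite module over such a subgroup is finite over $N$. By point 1 of Lemma \ref{lem.T}, this kernel is zero. So $H_0$ contains a nonzero finite $(A,N)$-submodule. By the same lemma, it contains a nonzero finite $(A,N_F)$-submodule with $F$ finite. Choose $F$ minimal. If $t,t' \in F$ are distinct and not adjacent, then $N_F$ is the free product of $N_{F \setminus \{t\}}$ and $N_{F \setminus \{t'\}}$ amalgamated over $N_{F \setminus \{t,t'\}}$, and point 2 of Lemma \ref{lem.T} contradicts the minimality.

\emph{Step 2. If $s \sim s'$ and $t \not\sim t'$, then $q(s,t) q(s',t') = 0$.}

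Put $A = K_s \times K_{s'}$. First suppose that $t \neq t'$. A clique $F$ omits $t$ or $t'$, so that $N_F$ is contained in $N^t$ or $N^{t'}$. The range of $q(A,t) q(A,t')$ therefore contains no nonzero finite $(A,N_F)$-submodule, and is zero by Step 1. This suffices, because $q(s,t) \leq q(A,t)$ and $q(s',t') \leq q(A,t')$.

Next suppose that $t = t'$. If the range of $q(s,t) q(s',t)$ is nonzero, it contains a nonzero finite $(A,N)$-submodule, because $z(A,N) = 1$. On that submodule, $z(K_s,N^t)$ and $z(K_{s'},N^t)$ vanish. This contradicts Lemma \ref{lem.solid}.

\emph{Step 3. We have $\bigvee_t q(s,t) = 1$ for every $s$.}

For a clique $F$, the group $N_F$ is the direct product of the $K_t$, $t \in F$. By point 3 of Lemma \ref{lem.tight},
\[
z(K_s,N_F) \wedge \bigwedge_{t \in F} z(K_s,N^t) = z(K_s,\{e\}) = 0 \; .
\]
By Step 1, the range of $\bigwedge_{t \in S} z(K_s,N^t)$ is zero.

\emph{Step 4. If $t_1 \neq t_2$, then $q(s,t_1) q(s,t_2) = 0$.}

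Take a triangle $\{s,s',s''\}$. If the product is nonzero, Step 3 provides $t',t''$ such that the commuting projections $q(s,t_1)$, $q(s,t_2)$, $q(s',t')$ and $q(s'',t'')$ have a nonzero product. The first argument of Step 2, applied to $A = K_s$, shows that $t_1 \sim t_2$. By Step 2, $\{t_1,t_2,t',t''\}$ is then a clique with four vertices, which does not exist.
\end{proof}

\section{Borel fields of group von Neumann algebras}\label{sec.groups}

The group $\cG$ acts on $N$ by permuting the subgroups $K_s$. We define
\[
\Gamma_x = N \rtimes_{\rho_x} \Sigma \quad\text{and}\quad M_x = L(\Gamma_x) \; .
\]
By \cite[Definition 1.1]{IPR19}, two groups are \emph{von Neumann equivalent} if they have commuting trace preserving actions on a nonzero semifinite von Neumann algebra $(\cM,\Tr)$, each admitting a fundamental domain of finite trace. A fundamental domain is a projection whose translates add up to $1$.

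\begin{theorem}\label{thm.groups}
The groups $\Gamma_x$ depend on $x$ in a Borel way and $(M_x)_{x \in X}$ is a Borel field of II$_1$ factors. For $x,y \in X$, the following are equivalent.
\begin{enumerate}
\item $x E y$.
\item $\Gamma_x$ and $\Gamma_y$ have isomorphic subgroups of index $2$.
\item $M_x$ and $M_y$ have isomorphic subfactors of index $2$.
\item $M_x$ and $M_y$ are virtually isomorphic.
\item $M_x$ and $M_y$ are W$^*$-correlated.
\item $\Gamma_x$ and $\Gamma_y$ are von Neumann equivalent.
\item For some injective factor $R$, there is a unital normal embedding of $M_x$ into $M_y \ovt R$ with a faithful normal conditional expectation.
\end{enumerate}
\end{theorem}

\begin{proof}
All $\Gamma_x$ have the same underlying set $N \times \Sigma$, and the product of two given elements is a locally constant function of $x$. By \cite[Proposition 8.8]{VW24}, the algebras $M_x \subset B(\ell^2(N \times \Sigma))$ form a Borel field.

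We check that $\Gamma_x$ has infinite conjugacy classes. If $n \in N_F \setminus \{e\}$ with $F$ finite, take $s \notin F$ without neighbors in $F$. Then $N_{F \cup \{s\}} = N_F * K_s$, so that the conjugates of $n$ by elements of $K_s$ are distinct. If $g \in \Sigma \setminus \{0\}$, then $\rho_x(g) \notin \cA$ moves the vertex $s = U_1 \in \cG/U_1$. Applying $\kappa_s$ to the component in $N$, we see that the conjugates of any element $ng$ by elements of $K_s$ are distinct.

1 $\Rightarrow$ 2. Take $\chi$ and $a_0$ as in Theorem \ref{thm.core}. Since $\rho_y(g) = a_0 \rho_x(g) a_0^{-1}$ for $g \in \ker \chi$, the map $(n,g) \mapsto (a_0 \cdot n,g)$ is an isomorphism of $N \rtimes_{\rho_x} \ker \chi$ onto $N \rtimes_{\rho_y} \ker \chi$.

The implications 2 $\Rightarrow$ 3 $\Rightarrow$ 4 $\Rightarrow$ 7 are immediate. For II$_1$ factors, being W$^*$-correlated is the same as being von Neumann equivalent \cite{DrV25}. So 4 $\Rightarrow$ 5 holds by \cite{IPR19}, and 5 $\Leftrightarrow$ 6 is \cite[Theorem 1.5]{IPR19}. We show that each of 6 and 7 implies the following statement, and that this statement implies 1.
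\begin{itemize}
\item[$(*)$] For some tracial $(P,\tau)$, there is a nonzero finite $(\Gamma_x,\Gamma_y)$-module $H$ such that $z(K_s,\{e\}) = 0$ for all $s \in S$.
\end{itemize}

6 $\Rightarrow$ $(*)$. Let $p_x,p_y \in \cM$ be fundamental domains of finite trace for $\Gamma_x$ and $\Gamma_y$. Put
\[
\cM_1 = \cM \rtimes (\Gamma_x \times \Gamma_y) \; , \quad P = p_y \cM_1 p_y \; , \quad H = L^2(\cM_1) p_y \; .
\]
Both groups act on $H$ by left multiplication and $P$ acts on the right. We turn the action of $\Gamma_y$ into a right action by taking inverses. Since $H$ is the orthogonal sum of the $\Gamma_y$-translates of $p_y H = L^2(P)$, it is the standard right module over $P[\Gamma_y]$.

Let $p_s$ be the sum of the translates of $p_x$ over a set of representatives for $K_s \backslash \Gamma_x$. The $K_s$-conjugates of $p_s$ add up to $1$. If $r$ is a projection that commutes with $P$ and $\pi(K_s)$, its canonical trace in the commutant of $P$ is thus $\sum_{k \in K_s} \Tr(p_s r p_s)$, which is $0$ or $\infty$. So $z(K_s,\{e\}) = 0$.

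7 $\Rightarrow$ $(*)$. Composing the expectation with the trace of $M_x$, we get a faithful normal state $\vphi$ on $M_y \ovt R$ whose centralizer contains $M_x$. The continuous core of $M_y \ovt R$ is $M_y \ovt c(R)$, with the product trace, where the core $c(R)$ of $R$ is injective and semifinite. In this core, $M_x$ commutes with $L_\vphi(\R)$, and hence with a nonzero projection $p$ of finite trace. Choose a projection $r \in c(R)$ of finite trace such that $H_1 = p L^2(M_y \ovt c(R)) (1 \ot r)$ is nonzero, and put $P = r c(R) r$.

Then $H_1$ has finite dimension over $P[\Gamma_y]$, and thus contains a nonzero finite $(\Gamma_x,\Gamma_y)$-submodule $H$. A nonzero finite $(K_s,\{e\})$-submodule would give a normal embedding of the noninjective factor $L(K)$ into a corner of the finite injective algebra $M_n(\C) \ot P$. So $z(K_s,\{e\}) = 0$.

$(*)$ $\Rightarrow$ 1. Let $q$ be the quantum endomorphism given by Proposition \ref{prop.modules}, and $Q$ the projection valued measure given by Proposition \ref{prop.graph}. For $g \in \Sigma$, formula \eqref{eq.conj} says that
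\[
\pi(g) q(s,t) \pi(g)^* = q(\rho_x(g)s,t) \quad\text{and}\quad R_g q(s,t) R_g^* = q(s,\rho_y(g)t) \; .
\]
By the uniqueness of $Q$, we get for every Borel set $U \subset \cG$ that
\[
\pi(g) Q(U) \pi(g)^* = Q(U \rho_x(g)^{-1}) \quad\text{and}\quad R_g Q(U) R_g^* = Q(\rho_y(g) U) \; .
\]
All $Q(U)$ commute with $P[N]$. If $U = \rho_y(\Sigma) U$, it follows that $Q(U)$ belongs to the commutant of $P[\Gamma_y]$. Since $H$ is finite, this commutant has a normal tracial state $\tau'$. It also contains the unitaries $\pi(g)$. So $U \mapsto \tau'(Q(U))$ is a probability measure on $\rho_y(\Sigma) \backslash \cG$ that is invariant under $\rho_x(\Sigma)$. By Theorem \ref{thm.core}, $x E y$.
\end{proof}

\section{Borel fields of ergodic transformations and injective factors}\label{sec.ergodic}

By a \emph{transformation}, we mean a measure preserving Borel automorphism of a standard nonatomic probability space. A \emph{finite extension} of a transformation of $W$ is a skew product over it on $W \times \{1,\ldots,n\}$, with the uniform measure on the second coordinate.

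\begin{theorem}\label{thm.ergodic}
There exist a Borel family $(T_x)_{x \in X}$ of ergodic transformations and a Borel field $(R_x)_{x \in X}$ of injective factors of type III$_0$ such that the following are equivalent for all $x,y \in X$.
\begin{enumerate}
\item $x E y$.
\item $T_x$ and $T_y$ have isomorphic ergodic two point extensions.
\item $T_x$ is a quotient of a finite extension of $T_y$.
\item $R_x$ and $R_y$ are isomorphic to subfactors of index $2$ of the same factor.
\item $R_x$ and $R_y$ are virtually isomorphic.
\end{enumerate}
\end{theorem}

We first build one transformation whose self-joinings remember the graph $S$. Fix a weakly mixing transformation $T_0$ of $(Y,m)$ with minimal self-joinings of all orders \cite{Rud79}. We also write $T_0$ for its diagonal action on any power $Y^I$. The defining property is the following. For finite $I$, every ergodic $T_0$-invariant probability measure on $Y^I$ with marginals $m$ is a product over the blocks of a partition of $I$, where within each block the coordinates are images of each other under fixed powers of $T_0$. The use of $Y^I$ to turn permutations of $I$ into dynamics is also due to \cite{Rud79}. We record the edges of $S$ by circle extensions.

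A $\T$-valued function is a \emph{coboundary} if it is a.e.\ of the form $(h \circ T_0)/h$ with $h$ measurable and $\T$-valued. We use the following classical fact, due to Anzai and Furstenberg (see \cite{Anz51} and \cite[Chapter 3]{Fur81}).
\begin{itemize}
\item[(AF)] Consider the extension of an ergodic transformation by a cocycle with values in a compact metrizable abelian group. Assume that no nontrivial character turns the cocycle into a coboundary. Then the product with the Haar measure is ergodic, and it is the only invariant probability measure that projects onto the given measure on the base.
\end{itemize}

\begin{lemma}\label{lem.cocycle}
There is a symmetric Borel function $f : Y \times Y \to \T$ with the following property. Let $I$ be countable, let $\{t_j,t'_j\}$, $j=1,\ldots,r$, be distinct two element subsets of $I$ with $r \geq 1$, and let $k_j,l_j,n_j \in \Z$ with $n_j \neq 0$. Then
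\[
F(\xi) = \prod_{j=1}^r f(T_0^{k_j} \xi_{t_j},T_0^{l_j} \xi_{t'_j})^{n_j}
\]
is not a coboundary on $(Y^I,m^I)$.
\end{lemma}

\begin{proof}
Let $\cF$ be the connected Polish group of symmetric measurable functions $Y \times Y \to \T$, with convergence in measure. For $f \in \cF$, define on $Y^\N$ the function
\[
\square f(\xi) = f(\xi_1,\xi_3) \, f(\xi_2,\xi_4) \, f(\xi_1,\xi_4)^{-1} \, f(\xi_2,\xi_3)^{-1} \; .
\]
For $n \geq 1$, let $\cF_n$ be the analytic subgroup of all $f$ such that $\square f^n$ is a coboundary. We claim that $\cF_n$ is meager.

Otherwise, $\cF_n$ is open by Pettis' theorem \cite[Theorem 9.9]{Kec95}, and thus equal to $\cF$. Write $\square f^n = (H_f \circ T_0)/H_f$. By ergodicity, $H_f$ is unique up to a constant. The homomorphism $f \mapsto H_f$ from $\cF$ to the Polish group $L^0(Y^\N,\T)/\T$ has a closed graph and is therefore continuous. By Rokhlin's lemma, take $Y_k \subset Y$ with $m(Y_k) = 1/2$ and $m(Y_k \mathbin{\triangle} T_0 Y_k) \to 0$. Put
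\[
h_k = \exp(\pi i \, 1_{Y_k \times Y_k}/n) \quad\text{and}\quad f_k = (h_k \circ T_0)/h_k \; .
\]
Then $f_k \to 1$, while $H_{f_k} = \square h_k^n$ takes the values $-1$ and $1$ with probabilities $1/4$ and $3/4$. This contradicts the continuity and proves the claim.

Choose $f$ outside all $\cF_n$ and suppose that $F$ is a coboundary. Take two independent copies of the variable $\xi_{t_1}$ and two of $\xi_{t'_1}$, and form the alternating product of the four resulting values of $F$. This is again a coboundary. All factors with $j \neq 1$ cancel, because each of them misses one of the two variables. After applying powers of $T_0$ to the four special coordinates, we are left with $\square f^{n_1}$. So $f \in \cF_{|n_1|}$, a contradiction.
\end{proof}

Let $\cE$ be the edge set of $S$. Equip $Z = Y^S \times \T^\cE$ with the product measure $\zeta$ and define
\[
T(\xi,\theta) = \bigl( T_0 \xi , \, (f(\xi_s,\xi_{s'}) \, \theta_{ss'})_{ss' \in \cE} \bigr) \; .
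\]
By Lemma \ref{lem.cocycle} and (AF), $T$ is ergodic. The group $\cG$ acts on $Z$ by permuting the coordinates. Since $f$ is symmetric, this action commutes with $T$.

We call a probability measure on a product of two standard Borel spaces \emph{thin} if it is concentrated on a Borel set $L$ such that $\{z \mid (z,z') \in L\}$ is countable for every $z'$. Under a thin measure, a function of $z$ with nonatomic law is never independent of $z'$.

\begin{lemma}\label{lem.joining}
Let $\lambda$ be a thin ergodic self-joining of $T$. Denote the two coordinates by $z = (\xi,\theta)$ and $z' = (\xi',\theta')$. There is a unique map $\sigma_\lambda : S \to S$ for which there are integers $k_s$ with $\xi_s = T_0^{k_s} \xi'_{\sigma_\lambda(s)}$ $\lambda$-a.e. This map is a graph homomorphism.
\end{lemma}

\begin{proof}
Fix $s$ and suppose that no relation $\xi_s = T_0^k \xi'_t$ holds a.e. By the minimal self-joining property, $(\xi_s,\xi')$ has law $m \times m^S$. By Lemma \ref{lem.cocycle} and (AF), the law of $(\xi_s,\xi',\theta')$ is then $m \times \zeta$, contradicting thinness. So a map $\sigma = \sigma_\lambda$ exists. It is unique because the $\xi'_t$ are independent, and injective because the $\xi_s$ are independent.

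Suppose that $s \sim s'$ and $\sigma(s) \not\sim \sigma(s')$. The law of $(\xi',\theta_{ss'},\theta')$ is invariant under the extension of $(Y^S,T_0)$ by the $\T \times \T^\cE$-valued cocycle
\[
\xi' \mapsto \bigl( f(T_0^{k_s} \xi'_{\sigma(s)},T_0^{k_{s'}} \xi'_{\sigma(s')}) , \, (f(\xi'_t,\xi'_{t'}))_{tt' \in \cE} \bigr) \; .
\]
The two element sets that occur here are distinct. By Lemma \ref{lem.cocycle} and (AF), $\theta_{ss'}$ is independent of $z'$. This again contradicts thinness.
\end{proof}

The group $J = \Z \times \Sigma$ acts on $Z$ by $\beta_x(n,g) = T^n \rho_x(g)$. To pass from $J$ to a single transformation, we use a standard device from the spectral theory of skew products, namely a cocycle with prescribed values at the rigidity times of an odometer.

Equip $\Omega = \prod_{k \geq 0} \{0,\ldots,k+1\}$ with the uniform product measure and let $O$ be the odometer. Put $n_k = (k+1)!$, which is the period of $O$ on the first $k$ digits. Let $(j_k)_{k \geq 0}$ be a sequence in which every element of $J$ occurs infinitely often.

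\begin{lemma}\label{lem.odometer}
There is a Borel map $\vphi : \Omega \to J$ such that $\sum_{i=0}^{n_k-1} \vphi(O^i \om) = j_k$ whenever $\om_k \neq k+1$.
\end{lemma}

\begin{proof}
Put $\vphi(\om) = c_k$ if $\om_k$ is the first nonmaximal digit of $\om$, for elements $c_k \in J$ to be chosen. Assume that $\om_k \neq k+1$. For $0 \leq i < n_k$, the first $k$ digits of $O^i \om$ take each possible value once. When they are all maximal, the next digit is still $\om_k$, so that this term equals $c_k$. The other terms add up to an element that only depends on $c_0,\ldots,c_{k-1}$. We can thus choose the $c_k$ recursively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ergodic}]
On $W = \Omega \times Z$, define
\[
T_x(\om,z) = (O\om,\beta_x(\vphi(\om)) z) \; .
\]
This is a Borel function of $(x,\om,z)$. By Lemma \ref{lem.odometer}, we have for every $j \in J$, in the weak topology,
\begin{equation}\label{eq.limit}
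T_x^{n_k} \to \id \times \beta_x(j) \quad\text{as $k \to \infty$ with $j_k = j$.}
\end{equation}
These subsequences do not depend on $x$. A $T_x$-invariant function is invariant under $\id \times T$, hence only depends on $\om$, and hence is constant. So $T_x$ is ergodic.

Let $R_{0,1}$ be the injective II$_\infty$ factor and $\vartheta$ an automorphism that scales its trace by $e^{-1}$. For an ergodic transformation $T'$ of a space $W'$, the crossed product
\[
R(T') = (L^\infty(W') \ovt R_{0,1}) \rtimes_{T' \ot \vartheta} \Z
\]
is an injective factor of type III$_0$. With the appropriate direction of time, its flow of weights is the flow built over $T'$ under the constant function $1$ (see \cite[Chapter XII]{Tak03}). Put $R_x = R(T_x)$. We can realize $R_x$ on the fixed Hilbert space $L^2(W) \ot L^2(R_{0,1} \rtimes_\vartheta \Z)$, where it is generated by $L^\infty(W) \ovt R_{0,1}$ and the tensor product of the Koopman operator of $T_x$ with the unitary implementing $\vartheta$. So $(R_x)_{x \in X}$ is a Borel field by \cite[Proposition 8.8]{VW24}.

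1 $\Rightarrow$ 2. Take $\chi$, $a_0$, $a_1$ as in Theorem \ref{thm.core} and put $\chi(n,g) = \chi(g)$. On $\Omega \times \F_2 \times Z$, define
\[
\widetilde{T}_x(\om,i,z) = (O\om, \, i + \chi(\vphi(\om)), \, \beta_x(\vphi(\om))z) \; ,
\]
and define $\widetilde{T}_y$ similarly. Since $\beta_y(j) a_i = a_{i+\chi(j)} \beta_x(j)$, the map $(\om,i,z) \mapsto (\om,i,a_i z)$ conjugates $\widetilde{T}_x$ to $\widetilde{T}_y$. As in \eqref{eq.limit}, a $\widetilde{T}_x$-invariant function is invariant under all maps $(\om,i,z) \mapsto (\om,i+\chi(j),\beta_x(j)z)$. It therefore depends neither on $z$ nor on $i$, and is constant.

2 $\Rightarrow$ 4. Exchanging the two points in each fiber defines an automorphism of order $2$ of the factor associated with the common extension. Its fixed point algebra is $R_x$, which thus has index $2$. The same holds for $R_y$.

The implications 2 $\Rightarrow$ 3 and 4 $\Rightarrow$ 5 are trivial. We show that each of 3 and 5 implies that $T_x$ and $T_y$ have a thin joining, and that this implies 1.

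Assume 3 and let $\psi : W \times \{1,\ldots,n\} \to W$ be the quotient map. The law of $(\psi(w,i),w)$ is a thin joining.

Assume 5. By \cite{HK88}, the flows of weights of a type III factor and of a finite index subfactor have a common finite-to-one extension. Passing to time one maps, we get a finite extension of $T_y \times \id$ on $W \times [0,1)$, with a nonsingular equivariant map to $(W \times [0,1),T_x \times \id)$. As in the previous paragraph, this gives a thin probability measure on $(W \times [0,1))^2$ that is invariant under $(T_x \times \id) \times (T_y \times \id)$ and has absolutely continuous marginals. Condition on the two coordinates in $[0,1)$. Almost every conditional measure is thin and $(T_x \times T_y)$-invariant. The marginals of these conditional measures are invariant and average to absolutely continuous measures on $W$. By ergodicity, almost all of them equal the given measure. So we get a thin joining.

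Finally, take a thin joining of $T_x$ and $T_y$. By \eqref{eq.limit}, it is invariant under $(\id \times \beta_x(j)) \times (\id \times \beta_y(j))$ for all $j \in J$. Condition on the two coordinates in $\Omega$. Almost every conditional measure on $Z \times Z$ is thin and invariant under all $\beta_x(j) \times \beta_y(j)$. Since $T$ is ergodic, almost every one has marginals $\zeta$. Fix such a measure and let $\nu$ be its ergodic decomposition under $T \times T$.

Then $\nu$-a.e.\ $\lambda$ is a thin ergodic self-joining of $T$. By uniqueness of the ergodic decomposition, $\nu$ is invariant under the maps $\lambda \mapsto (\rho_x(g) \times \rho_y(g))_* \lambda$. By Lemma \ref{lem.joining} and Proposition \ref{prop.graph}, $\sigma_\lambda$ coincides on $V$ with a unique $f_\lambda \in \cG$. The map $\lambda \mapsto f_\lambda$ is Borel, because $\sigma_\lambda(s) = t$ if and only if $\lambda(\xi_s = T_0^k \xi'_t) = 1$ for some $k \in \Z$. Applying $\rho_x(g) \times \rho_y(g)$ to $\lambda$ replaces $f_\lambda$ by $\rho_y(g) f_\lambda \rho_x(g)^{-1}$. So the image of $\nu$ in $\rho_y(\Sigma) \backslash \cG$ is invariant under $\rho_x(\Sigma)$. By Theorem \ref{thm.core}, $x E y$.
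\end{proof}

\section{Complete analytic equivalence relations}\label{sec.complete}

We parametrize factors by the Effros Borel space of von Neumann algebras on $\ell^2$. By \cite[Proposition 12.6]{VW24}, every Borel field is given by a Borel map into this space. We parametrize countable groups by their multiplication tables, and transformations by the Polish group of measure preserving automorphisms of $[0,1]$.

\begin{theorem}\label{thm.main}
Each of the following is a complete analytic equivalence relation.
\begin{enumerate}
\item Virtual isomorphism of factors of any fixed type II$_1$, II$_\infty$ or III$_\lambda$ with $0 \leq \lambda \leq 1$.
\item Virtual isomorphism of injective factors of type III$_0$.
\item Commensurability of countable groups.
\item W$^*$-correlation of II$_1$ factors, and von Neumann equivalence of countable groups.
\item Having isomorphic finite extensions, for ergodic transformations.
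\end{enumerate}
\end{theorem}

\begin{proof}
Theorems \ref{thm.groups} and \ref{thm.ergodic} reduce the arbitrary analytic equivalence relation $E$ to each of these relations. For point 1, we use the field $(M_x \ovt R)_{x \in X}$, where $R$ is an injective factor of the required type. If $M_x \ovt R$ and $M_y \ovt R$ are virtually isomorphic, then $M_x$ embeds with expectation into $M_y \ovt R \ovt B(\ell^2)$, so that point 7 of Theorem \ref{thm.groups} applies.

It remains to see that the relations are analytic. In point 3, a witness consists of two subgroups and an isomorphism. In point 5, it consists of two cocycles with values in finite symmetric groups and a conjugacy of the skew products. In both cases, the conditions on the witness are Borel.

By the Pimsner--Popa characterization of finite index, $M$ and $M'$ are virtually isomorphic if and only if there are a normal unital $*$-homomorphism $\theta : M \ovt B(\ell^2) \to M' \ovt B(\ell^2)$, a normal unital positive map $\Phi$ in the other direction and $k \in \N$ such that $\Phi \circ \theta = \id$ and $k \, \theta \circ \Phi - \id$ is positive. As in the proof of \cite[Proposition 9.1]{VW24}, the normal maps between fibers of Borel fields form a standard Borel space. The conditions can be tested on dense sequences of Borel sections and are thus Borel.

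For point 4, we use \cite[Definition 1.4]{IPR19}. Pass to the algebra generated by the two type I factors in that definition and restrict it to a cyclic subspace. We find that tracial von Neumann algebras $M_1$ and $M_2$ with separable predual are von Neumann equivalent if and only if there are normal unital $*$-homomorphisms $\theta_i : B(L^2(M_i)) \to B(\ell^2)$ with two properties. First, $\theta_1(M_1)$ commutes with $\theta_2(M_2^{\mathrm{op}})$. Second, the images of the projections onto $\C 1$ are finite in the von Neumann algebra generated by both ranges. The first condition is Borel. The second is analytic, since finiteness of a projection is witnessed by a faithful normal state on $B(\ell^2)$ that is tracial on the corresponding corner. The statement for groups follows from \cite[Theorem 1.5]{IPR19}.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item None of the relations in Theorem \ref{thm.main} is Borel reducible to the orbit equivalence relation of a Borel action of a Polish group.
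\item Each of them is strictly more complex than isomorphism of factors, and than isomorphism of separable C$^*$-algebras.
\item Each of them has an equivalence class that is not Borel. In particular, there is a countable group $\Gamma$ such that neither the commensurability class of $\Gamma$ nor the virtual isomorphism class of the II$_1$ factor $L(\Gamma)$ is Borel.
\end{enumerate}
\end{corollary}

\begin{proof}
1.\ By \cite{KL97}, eventual equality of sequences of real numbers is not Borel reducible to such an orbit equivalence relation.

2.\ Both isomorphism relations are analytic, and they are Borel reducible to orbit equivalence relations by \cite{ST09} and \cite{EFP13}.

3.\ Take an analytic set $A \subset X$ that is not Borel and let $E$ be the equivalence relation whose only nontrivial class is $A$. Apply Theorems \ref{thm.groups} and \ref{thm.ergodic}, and consider the fiber over any $x \in A$.
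\end{proof}

\begin{thebibliography}{ABSZ17}\small\setlength{\itemsep}{0pt}

\bibitem[ABSZ17]{ABSZ17} S. Abramsky, R.S. Barbosa, N. de Silva and O. Zapata, The quantum monad on relational structures. In \emph{MFCS 2017}, LIPIcs \textbf{83}, 2017.

\bibitem[Anz51]{Anz51} H. Anzai, Ergodic skew product transformations on the torus. \emph{Osaka Math. J.} \textbf{3} (1951), 83--99.

\bibitem[BO08]{BO08} N.P. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations.} American Mathematical Society, 2008.

\bibitem[CDD22]{CDD22} I. Chifan, M. Davis and D. Drimbe, Rigidity for von Neumann algebras of graph product groups. I. Structure of automorphisms. arXiv:2209.12996.

\bibitem[CH89]{CH89} M. Cowling and U. Haagerup, Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one. \emph{Invent. Math.} \textbf{96} (1989), 507--549.

\bibitem[DoV24]{DoV24} M. Donvil and S. Vaes, W$^*$-superrigidity for cocycle twisted group von Neumann algebras. arXiv:2401.06053.

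\bibitem[DrV25]{DrV25} D. Drimbe and S. Vaes, W$^*$-correlations of II$_1$ factors and rigidity of tensor products and graph products. arXiv:2507.04691.

\bibitem[EFP13]{EFP13} G.A. Elliott, I. Farah, V. Paulsen, C. Rosendal, A.S. Toms and A. T\"ornquist, The isomorphism relation for separable C$^*$-algebras. \emph{Math. Res. Lett.} \textbf{20} (2013), 1071--1080.

\bibitem[Erd45]{Erd45} P. Erd\H{o}s, On a lemma of Littlewood and Offord. \emph{Bull. Amer. Math. Soc.} \textbf{51} (1945), 898--902.

\bibitem[FLR09]{FLR09} V. Ferenczi, A. Louveau and C. Rosendal, The complexity of classifying separable Banach spaces up to isomorphism. \emph{J. London Math. Soc.} \textbf{79} (2009), 323--345.

\bibitem[FRW11]{FRW11} M. Foreman, D.J. Rudolph and B. Weiss, The conjugacy problem in ergodic theory. \emph{Ann. of Math.} \textbf{173} (2011), 1529--1586.

\bibitem[Fur81]{Fur81} H. Furstenberg, \emph{Recurrence in ergodic theory and combinatorial number theory.} Princeton University Press, 1981.

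\bibitem[HK88]{HK88} T. Hamachi and H. Kosaki, Index and flow of weights of factors of type III. \emph{Proc. Japan Acad. Ser. A} \textbf{64} (1988), 11--13.

\bibitem[HN04]{HN04} P. Hell and J. Ne\v{s}et\v{r}il, \emph{Graphs and homomorphisms.} Oxford University Press, 2004.

\bibitem[HI25]{HI25} C. Horbez and A. Ioana, Rigidity for graph product von Neumann algebras. arXiv:2508.03662.

\bibitem[IPP08]{IPP08} A. Ioana, J. Peterson and S. Popa, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups. \emph{Acta Math.} \textbf{200} (2008), 85--153.

\bibitem[IPR19]{IPR19} I. Ishan, J. Peterson and L. Ruth, Von Neumann equivalence and properly proximal groups. arXiv:1910.08682.

\bibitem[Jon83]{Jon83} V.F.R. Jones, Index for subfactors. \emph{Invent. Math.} \textbf{72} (1983), 1--25.

\bibitem[Kec95]{Kec95} A.S. Kechris, \emph{Classical descriptive set theory.} Springer, 1995.

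\bibitem[KL97]{KL97} A.S. Kechris and A. Louveau, The classification of hypersmooth Borel equivalence relations. \emph{J. Amer. Math. Soc.} \textbf{10} (1997), 215--242.

\bibitem[Kos86]{Kos86} H. Kosaki, Extension of Jones' theory on index to arbitrary factors. \emph{J. Funct. Anal.} \textbf{66} (1986), 123--140.

\bibitem[LR05]{LR05} A. Louveau and C. Rosendal, Complete analytic equivalence relations. \emph{Trans. Amer. Math. Soc.} \textbf{357} (2005), 4839--4866.

\bibitem[LPS88]{LPS88} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs. \emph{Combinatorica} \textbf{8} (1988), 261--277.

\bibitem[MR16]{MR16} L. Man\v{c}inska and D.E. Roberson, Quantum homomorphisms. \emph{J. Combin. Theory Ser. B} \textbf{118} (2016), 228--267.

\bibitem[Oza04]{Oza04} N. Ozawa, Solid von Neumann algebras. \emph{Acta Math.} \textbf{192} (2004), 111--117.

\bibitem[Pop86]{Pop86} S. Popa, \emph{Correspondences.} INCREST preprint, 1986.

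\bibitem[Pop06]{Pop06} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. \emph{Invent. Math.} \textbf{165} (2006), 369--408.

\bibitem[PV10]{PV10} S. Popa and S. Vaes, Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity. \emph{Invent. Math.} \textbf{182} (2010), 371--417.

\bibitem[PV14]{PV14} S. Popa and S. Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups. \emph{J. Reine Angew. Math.} \textbf{694} (2014), 215--239.

\bibitem[Rud79]{Rud79} D.J. Rudolph, An example of a measure preserving map with minimal self-joinings, and applications. \emph{J. Analyse Math.} \textbf{35} (1979), 97--122.

\bibitem[ST09]{ST09} R. Sasyk and A. T\"ornquist, The classification problem for von Neumann factors. \emph{J. Funct. Anal.} \textbf{256} (2009), 2710--2724.

\bibitem[Tak03]{Tak03} M. Takesaki, \emph{Theory of operator algebras II.} Springer, 2003.

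\bibitem[Tho03]{Tho03} S. Thomas, The virtual isomorphism problem for finitely generated groups. \emph{Bull. London Math. Soc.} \textbf{35} (2003), 777--784.

\bibitem[VW24]{VW24} S. Vaes and L. Wouters, Borel fields and measured fields of Polish spaces, Banach spaces, von Neumann algebras and C$^*$-algebras. arXiv preprint, May 2024.

\bibitem[Wil14]{Wil14} J. Williams, Universal countable Borel quasi-orders. \emph{J. Symb. Log.} \textbf{79} (2014), 928--954.

\end{thebibliography}

\end{document}
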